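\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\one}{\bm{1}}
\newcommand{\sgn}{\mathrm{sgn}}

\title{\bf Conductivity and entanglement of the random hopping chain at the Dyson singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the half-filled chain with independent random hopping amplitudes, or equivalently the random XX spin chain. We prove that its averaged ac-conductivity diverges logarithmically at low frequency, with the constant predicted by Damle, Motrunich and Huse. We also prove the Refael--Moore law: the mean entanglement entropy of $L$ sites is equivalent to $\frac{\log 2}{3}\log L$. Both results follow from a limit theorem for the eigenfunctions, whose logarithmic amplitude is an additive functional converging to a Brownian local time.
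\end{abstract}

\noindent
2020 \textit{Mathematics Subject Classification:} 82B44, 60H25, 60J55.

\noindent
\textit{Keywords and phrases: Random Jacobi matrices, Random singlet phase, Kubo formula, Entanglement entropy, Local times.}

\section{Introduction and main result}

Consider a quantum particle on $\mathbb Z$ with random hopping amplitudes, that is, the operator on $\ell^2(\mathbb Z)$ given by
\[
(H\psi)_n=J_n\psi_{n+1}+J_{n-1}\psi_{n-1}.
\]

\begin{assumption}\label{ass}
The variables $J_n$ are i.i.d., with a density bounded by $Cx^{\gamma-1}\one_{(0,b]}(x)$ for some $C,\gamma,b>0$. We set $s^2=\mathrm{Var}(\log J_0)\in(0,\infty)$.
\end{assumption}

The spectrum of $H$ is symmetric, and the Lyapunov exponent is positive at every energy except $0$. We put the Fermi level at this exceptional energy and study two quantities.

\medskip
Let $X$ be the position operator and $V=i[H,X]$ the velocity. The velocity correlation measure is the finite symmetric measure on $\mathbb R^2$ with
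$\mathfrak m(I\times I')=\EE\langle\delta_0,\one_I(H)V\one_{I'}(H)V\delta_0\rangle$.
Kubo's formula gives the zero temperature \emph{conductivity}, averaged over the frequencies in $(0,\nu]$ as in Klein, Lenoble and M\"uller \cite{KLM}:
\[
\bar\sigma(\nu)=\frac\pi\nu\int\one_{\{E<0<E'\le E+\nu\}}\frac{\mathfrak m(\dr E,\dr E')}{E'-E}.
\]
Next, let $\chi$ be the projection onto the sites $1,\dots,L$, and let $h(x)=-x\log x-(1-x)\log(1-x)$. The \emph{entanglement entropy} of these sites is
\[
\mathcal S_L=\mathrm{tr}\,h\big(\chi\one_{(-\infty,0)}(H)\chi\big).
\]
Our main result gives the asymptotics of both, together with the spreading of a wave packet.

\begin{theorem}\label{main}
Under Assumption \ref{ass}, the following hold.
\begin{enumerate}[label=(\roman*)]
\item As $\nu\downarrow0$, $\quad\displaystyle\bar\sigma(\nu)\sim\frac{7\pi}{180\,s^2}\log\frac1\nu$.
\item As $L\to\infty$, $\quad\displaystyle\EE[\mathcal S_L]\sim\frac{\log2}{3}\log L$.
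\item As $t\to\infty$, $\quad\displaystyle\EE\|Xe^{-itH}\delta_0\|^2\sim\frac{7}{90\,s^2}\log^2t$.
\end{enumerate}
\end{theorem}

There is no condition on the strength of the disorder. By (i), Mott's formula $\bar\sigma(\nu)\approx\nu^2\log^2\nu$ fails at the band centre: the conductivity diverges, although the spectrum is pure point.

\medskip
Theorem \ref{main} comes from a description of the eigenfunctions. Almost surely, $H$ has simple pure point spectrum and no kernel, see Lemma \ref{averaging}. Let $(E_j)$ be its positive eigenvalues and $(\psi^j)$ real eigenfunctions, always normalized by $\|\psi^j\|^2=2$. Split such an eigenfunction as $\psi=u+v$, with $u$ supported on the even sites and $v$ on the odd sites. Then $u-v$ is an eigenfunction with the opposite eigenvalue, so $u$ and $v$ are unit vectors. We define their centres, the distance between the centres, and the widths by
\[
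x(e)=\sum_nne_n^2\quad(e=u,v),\qquad \ell=|x(u)-x(v)|,\qquad w_p=\Big(\sum_{e=u,v}\sum_n|n-x(e)|^pe_n^2\Big)^{1/p}.
\]
The density of states $\rho$ and the law $\QQ_E$ of a typical eigenfunction of energy $E$ are defined by
\begin{equation}\label{palm}
\EE\sum_j\tfrac12(\psi^j_0)^2\,G(E_j,\psi^j)=\int_0^\infty\rho(E)\,\QQ_E[G(E,\cdot)]\,\dr E,
\end{equation}
for $G\ge0$ invariant under translations and under the change of sign of $\psi$. Finally, let $\tau$ be the hitting time of $1$ by a three-dimensional Bessel process started at $0$:
\[
\EE[e^{-\lambda\tau}]=\frac{\sqrt{2\lambda}}{\sinh\sqrt{2\lambda}},\qquad\EE[\tau]=\frac13,\qquad\EE[\tau^2]=\frac7{45}.
\]

\begin{theorem}\label{singlet}
Under Assumption \ref{ass}, the density $\rho$ exists. Set $\Gamma=\log(1/E)$ and let $E\downarrow0$ outside a suitable Lebesgue null set. Then
\begin{enumerate}[label=(\roman*)]
\item $\rho(E)\sim s^2/(E\Gamma^3)$;
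\item under $\QQ_E$, the variable $s^2\ell/\Gamma^2$ converges to $\tau$ in law and with all its moments;
\item $\QQ_E[w_p^p]=o(\Gamma^{2p})$ for every integer $p\ge1$.
\end{enumerate}
\end{theorem}

Thus a low energy state has two narrow peaks, one on each sublattice, at a random distance of order $\log^2E$. In the language of spin chains, it is a singlet.

\subsection*{References}

The singularity of $\rho$ was found by Dyson \cite{Dys} in a solvable case. Eggarter and Riedinger \cite{ER} explained it by comparing the logarithm of the Riccati variable with a random walk between two barriers, a picture that we also use. Kotowski and Vir\'ag \cite{KV} proved the integrated form $\int_0^E\rho\sim s^2/(2\Gamma^2)$ for general laws, and De Moor, Sadel and Schulz-Baldes \cite{DSS} gave an error term. These results count eigenvalues and do not describe eigenfunctions.

\medskip
The singlet picture and the law of $\tau$ come from Fisher's non-rigorous renormalization group \cite{Fis}. From it, Damle, Motrunich and Huse \cite{DMH,MDH} predicted Theorem \ref{main}-(i), up to the normalization of Kubo's formula. Refael and Moore \cite{RM} predicted Theorem \ref{main}-(ii), which Laflorencie \cite{Laf} checked numerically. We know of no earlier proof of either law, even up to constants.

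\medskip
Rigorous results concern other situations. At a localized Fermi energy of the one-dimensional Anderson model, $\bar\sigma(\nu)\le C\nu^2|\log\nu|^3$ by \cite{KLM}, and the mean entropy is bounded by Pastur and Slavin \cite{PS}. M\"uller, Pastur and Schulte \cite{MPS} proved a logarithmic lower bound on the entropy of the random dimer model. The work closest to Theorem \ref{singlet} is that of Bovier and Faggionato \cite{BF}. They relate the lowest eigenvalues and eigenvectors of Sinai's walk in a finite interval to the deepest valleys of the potential. For the conductivity, we need infinite volume moment estimates in windows $[E,2E]$, which contain only a fraction of order $1/\Gamma$ of the states in $(0,E)$. Doubly reflected Brownian motion also appears in the work of Collin, Giacomin and Hu \cite{CGH} on Fisher's predictions for the random field Ising chain.

\medskip
One step of our proof parallels the work of B\'ethencourt \cite{Bet} on additive functionals of diffusions, which extends a method of Fournier and Tardif \cite{FT}. There, a change of space and time turns the process into a Brownian motion. After rescaling, an integrable function shrinks to a Dirac mass, and its additive functional converges to a local time along the given Brownian path. We prove a similar convergence for the Riccati chain of $H$, with Skorokhod's reflection equation in place of the occupation times formula. The logarithmic amplitude of a solution of $H\psi=E\psi$ is an additive functional of this chain, and we show that it behaves like $2\Gamma$ times a local time. Since $\Gamma\to\infty$, an eigenfunction then lives on a single interval where the local time is constant. Its two peaks are the endpoints of an excursion.

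\medskip
To pass from solutions to eigenfunctions we use spectral averaging, as in Simon and Wolff \cite{SW} and Delyon, Simon and Souillard \cite{DeSS}. The description of an eigenfunction by two solutions glued together is also known, see Rifkind and Vir\'ag \cite{RV} and Dumaz and Labb\'e \cite{DL}.

\subsection*{Plan of the paper}

Section \ref{prelim} introduces the Riccati chain and expresses $\QQ_E$ through it. Both theorems are proved in Section \ref{proofs}. Section \ref{appli} gives consequences for spin chains.

\subsection*{Notations}

We write $\xi_n=\log J_n$ and denote by $g$ the density of $\xi_0$, so that $g(t)\le Ce^{-\gamma|t|}$. Our statements are unchanged if $H$ is multiplied by a positive constant, so we assume $\EE[\xi_0]=0$. The walk $S$ is defined by $S_0=0$ and $S_n-S_{n-1}=(-1)^n\xi_{n-1}$. We let $N$ be the even integer closest to $\Gamma^2/s^2$. The constants $c,C>0$ do not depend on $E$.

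\section{Preliminaries}\label{prelim}

\subsection{Classical tools}\label{tools}

We use two facts on a centered random walk with finite nonzero variance, started at $0$. First, it exceeds $j\ge0$ before becoming negative with probability at least $c/(1+j)$, see \cite[Theorem 5.1.7]{LL}. Second, if its steps have a density, the central limit theorem holds in total variation \cite{Pro}.

\medskip
Let $(\bar Z_t)_{t\in\mathbb R}$ be the stationary reflected Brownian motion in $[-\frac12,\frac12]$:
\[
\bar Z_t=\bar Z_0+W_t+\mathcal L^\uparrow_t-\mathcal L^\downarrow_t .
\]
Here $W$ is a Brownian motion, and the local times $\mathcal L^\uparrow,\mathcal L^\downarrow$ are continuous, nondecreasing and null at time $0$. The supports of $\dr\mathcal L^\uparrow$ and $\dr\mathcal L^\downarrow$ are exactly $\{\bar Z=-\frac12\}$ and $\{\bar Z=\frac12\}$. The uniform law is the only invariant law, and it is reversible. The map sending a driving path to its reflection in an interval is Lipschitz for the uniform norm \cite{KLRS}.

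\medskip
Finally, the ordered singular values of two finite rank operators satisfy Mirsky's inequality \cite{Mir}: $\sum_i|\mathsf s_i(K)-\mathsf s_i(K')|\le\|K-K'\|_{\mathrm{tr}}$.

\subsection{The Riccati chain}

Fix $E>0$. For a solution of $H\psi=E\psi$, the vector $\Psi_n=(\psi_n,J_{n-1}\psi_{n-1})$ satisfies $\Psi_{n+1}=T_n\Psi_n$, where
\[
T_n=\begin{pmatrix}1/J_n&0\\0&J_n\end{pmatrix}\begin{pmatrix}E&-1\\1&0\end{pmatrix}.
\]
The closed group generated by the law of $T_0$ contains all positive diagonal matrices of determinant $1$. Since $E\neq0$, it preserves no finite union of lines. By Furstenberg's theorem \cite[Part A]{BL}, $r^{-1}\EE\log|T_{r-1}\cdots T_0x|$ has a positive limit, uniformly over unit vectors $x$. By Oseledets' theorem, there is a.s.\ a solution which is square summable at $-\infty$. It is unique up to a factor, since Wronskians are constant. In this subsection, $\psi$ denotes this solution.

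As $\|T_0\|$ has a finite positive moment, there are $r,\epsilon>0$ with $\sup_{|x|=1}\EE|T_{r-1}\cdots T_0x|^{-\epsilon}<1$. This inequality persists for nearby energies and can be iterated. The direction of $\Psi_{-r}$ is independent of $(T_n)_{n\ge-r}$. Hence, for each $E_0>0$,
\begin{equation}\label{furst}
\EE\big[1\wedge(|\Psi_{-r}|^2/|\Psi_0|^2)\big]\le C_{E_0}e^{-c_{E_0}r},\qquad E\in[E_0,2b].
\end{equation}

The variable $z_n=J_n\psi_{n+1}/\psi_n$ depends only on $(J_k)_{k<n}$. The sequence $(z_n)$ is a stationary Markov chain:
\[
z_{n+1}=E-J_n^2/z_n .
\]
It a.s.\ avoids $0$ and $\infty$, because $J_n$ has a density. We write $\PP_z$ for the law of the chain started at $z\ne0$. Set
\[
q_n=\sum_{k\le n}(-1)^k\psi_k^2,\qquad M_n=\sum_{k\le n}\psi_k^2 .
\]
Multiplying the equation at site $k$ by $(-1)^k\psi_k$ and summing, we get
\begin{equation}\label{q}
Eq_n=(-1)^nz_n\psi_n^2,\qquad\frac{q_{n-1}}{q_n}=1-\frac E{z_n}=\Big(1-\frac{Ez_{n-1}}{J_{n-1}^2}\Big)^{-1}.
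\end{equation}
Thus $A_n=\log|q_n/q_0|$ is an additive functional of the chain, with increments $\Delta_n=-\log|1-E/z_n|$. We write $D_{m,n}=\sum_{m<k\le n}\Delta_k^-$ for the sum of their negative parts.

Our change of space is $Y_n=\frac12\log|z_n|$ and $Z_n=(-1)^nY_n$. Since $|z_nz_{n-1}|=J_{n-1}^2e^{\Delta_n}$,
\begin{equation}\label{Z}
Z_n-Z_{n-1}=S_n-S_{n-1}+\tfrac12(-1)^n\Delta_n .
\end{equation}
So $Z$ moves like the martingale $S$ as long as $|z_n|$ is much larger than $E$. Moreover $Z$ hardly leaves $[-\Gamma/2,\Gamma/2]$. Indeed, $\PP_z(|z_1|\le Ee^{-r})\le Ce^{-r}$ because $g$ is bounded, and $|z_2|\le E+b^2/|z_1|$. Therefore
\begin{equation}\label{confine}
\PP_z(|Z_n|>\Gamma/2+r)\le Ce^{-2r},\qquad n\ge2,\ r\ge0,\ E\le1 .
\end{equation}

Lastly, put $d_n=\min(|q_n|,\psi_{n+1}^2)\one_{\{(-1)^nq_n>0\}}$. Then $|q_{n+1}|-|q_n|=\psi_{n+1}^2-2d_n$, so
\begin{equation}\label{M}
M_n=|q_n|+2\sum_{k<n}d_k,\qquad d_n=\kappa_n|q_n|,\qquad\kappa_n=\one_{\{z_n>0\}}\min(1,Ez_n/J_n^2).
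\end{equation}
The definitions of $q_n$ and $d_n$ also apply to an eigenfunction. In that case $|q_n|\le1$ and $\sum_nd_n=1$. Also $\|q\|_1=\sum_n|q_n|$ is the Wasserstein distance between the probability measures $u^2$ and $v^2$, whence
\begin{equation}\label{wass}
\ell\le\|q\|_1\le\ell+w_1 .
\end{equation}

\subsection{Counting eigenfunctions}

After the reflection $n\mapsto1-n$, the same construction applies to the solution which is square summable at $+\infty$. We mark the resulting objects with a prime. The chain $(z'_n)_{n\le0}$ depends only on $(J_k)_{k>0}$, and is an independent copy of $(z_n)_{n\le0}$. The two solutions match exactly when $J_0^2=z_0z_0'$. If $z_0z_0'>0$, we denote by $\psi^E$ the normalized eigenfunction obtained by giving $J_0$ the value $e^{Y_0+Y_0'}$.

\begin{lemma}\label{averaging}
Almost surely, $H$ has simple pure point spectrum and no kernel. For every measurable $F\ge0$ which is even in $\psi$,
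\begin{equation}\label{avg}
\EE\sum_j|q_0(\psi^j)|F(E_j,\psi^j)=\int_0^\infty\EE\big[g(Y_0+Y_0')\one_{\{z_0z_0'>0\}}F(E,\psi^E)\big]\frac{\dr E}E .
\end{equation}
\end{lemma}

\begin{proof}
Fix $(J_k)_{k\ne0}$ and write $J_0=e^t$. By Fubini's theorem and the symmetry $E\mapsto-E$, we may assume that $z_0,z_0'\in\mathbb R\setminus\{0\}$ are defined for a.e.\ $E\in\mathbb R$.

Let $H_-$ be the restriction of $H$ to $\{n\le0\}$. The function $z(\zeta)=1/\langle\delta_0,(\zeta-H_-)^{-1}\delta_0\rangle$ maps the upper half-plane to itself. For a.e.\ $E$, the left solution satisfies $(E-H_-)\psi=z_0\psi_0\delta_0$, and $E$ is not an eigenvalue of $H_-$. Hence $z(E+i0)=z_0$. We define $z'(\zeta)$ in the same way on $\{n\ge1\}$.

Let $\mu_{m,n}$ be the spectral measure of $H$ for the pair $(\delta_m,\delta_n)$. Schur's formula gives $\langle\delta_0,(\zeta-H)^{-1}\delta_1\rangle=e^t/(zz'-e^{2t})$, and so
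\[
\int_{t_1}^{t_2}\!\!\int\frac{2e^t\mu_{0,1}(\dr E)}{\zeta-E}\,\dr t=\log(zz'-e^{2t_1})-\log(zz'-e^{2t_2}),
\]
with arguments in $(0,2\pi)$. The imaginary part is bounded. Apart from countably many values of $t_1,t_2$, its boundary value at a.e.\ $E$ is $-\pi\,\sgn(z_0)\one_{\{z_0z_0'>0,\ t_1<Y_0+Y_0'<t_2\}}$. Stieltjes inversion now identifies the signed measure $2e^t\mu_{0,1}(\dr E)\dr t$. Its total variation is
\begin{equation}\label{tv}
2e^t|\mu_{0,1}|(\dr E)\,\dr t=\one_{\{z_0z_0'>0\}}\,\delta_{Y_0+Y_0'}(\dr t)\,\dr E .
\end{equation}
The right side is carried by pairs $(t,E)$ for which $E$ is an eigenvalue. Thus $\mu_{0,1}$ is a.s.\ pure point, and by stationarity so is every $\mu_{n,n+1}$. Since $E\mu_{n,n}(\dr E)=J_n\mu_{n,n+1}(\dr E)+J_{n-1}\mu_{n-1,n}(\dr E)$, the spectrum is pure point. It is simple because Wronskians are constant.

At $E=0$, on each sublattice, a solution either vanishes or has a modulus whose logarithm is a recurrent random walk. So there is no kernel.

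Finally, the atom of $2J_0|\mu_{0,1}|$ at $E_j$ is $J_0|\psi^j_0\psi^j_1|=E_j|q_0(\psi^j)|$. Integrating $g(t)F/E$ against \eqref{tv} over $E>0$ and taking expectations gives \eqref{avg}.
\end{proof}

Let $\omega_0(E,\psi)\ge0$ and $\omega_n(E,\psi)=\omega_0(E,\psi_{\cdot+n})$. Inserting $1=\frac12\sum_n\psi_{-n}^2$ and using stationarity gives the mass transport identity
\begin{equation}\label{mtp}
\EE\sum_j\omega_0(E_j,\psi^j)=\EE\sum_j\tfrac12(\psi_0^j)^2\sum_n\omega_n(E_j,\psi^j).
\end{equation}
We introduce two finite measures on the pair of chains:
\[
\Lambda_E=g(Y_0+Y_0')\one_{\{z_0,z_0'>0\}}\min(1,E/z_0')\cdot\PP,\qquad\mathsf P_E=\Gamma g(Y_0+Y_0')\cdot\PP\quad(E<1).
\]
Under these measures, functionals of an eigenfunction are evaluated at $\psi^E$. Apply \eqref{avg} and \eqref{mtp} with $\omega_0=d_0G$, and then with $\omega_0=|q_0|G$. We find that $\rho$ exists and that, for a.e.\ $E$ and every function $G\ge0$ of $(\|q\|_1,\ell,w_1,w_2,\dots)$,
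\begin{equation}\label{two}
E\rho(E)\QQ_E[G]=\Lambda_E[G],\qquad\Gamma\Lambda_E\big[\|q\|_1G\big]=\mathsf P_E[G;\,z_0z_0'>0].
\end{equation}
The first formula will give upper bounds. The second will identify the limit.

\section{Main proofs}\label{proofs}

In Subsection \ref{occ} we bound the occupation times of the chain. In Subsection \ref{brown} we show that $A$ converges to a local time. Theorem \ref{singlet} is proved in Subsection \ref{glue} and Theorem \ref{main} in Subsection \ref{end}. Unless stated otherwise, $E$ is small and limits are taken as $E\downarrow0$.

\subsection{Occupation times}\label{occ}

Put $\theta=\min(\gamma,1)/3$ and
\[
\alpha(z)=\one_{\{z>0\}}\min(1,Ez)^\theta,\qquad\beta(z)=\one_{\{z>0\}}\min(1,E/z)^\theta .
\]

\begin{lemma}\label{occupation}
There is $\lambda_0>0$ such that, for all $z\neq0$ and $y\in\mathbb R$,
\begin{enumerate}[label=(\roman*)]
\item $\EE_z\big[(\sum_{0\le n<N}\alpha(z_n))^2\big]\le C$ and $\EE_z\big[(\sum_{0\le n<N}\beta(z_n))^2\big]\le C\Gamma^2$;
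\item $\EE_z\sum_{0\le n<N}\kappa_n\le C$ and $\EE_z\exp(\lambda_0D_{0,N})\le2$;
\item in the stationary regime, $\EE[g(y+Y_0)]\le C/\Gamma$, and $\PP(Y_0\in\cdot\,,|z_0|>2E)$ has a density bounded by $C/\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Item (i).} Call $n$ a \emph{restart} if $0<z_n<E$. If $Ez_n>J_n^2$, then $n+1$ is a restart. If $0<Ez_n<J_n^2$, then $z_{n+1}<0$ and
\begin{equation}\label{twostep}
z_{n+2}=E+\frac{J_{n+1}^2}{J_n^2}\,\frac{z_n}{1-Ez_n/J_n^2}\ \ge\ \frac{J_{n+1}^2}{J_n^2}z_n .
\end{equation}

\textit{Step 1: the number of restarts.} Suppose that $0$ is a restart and that $\max_{k\le N}|S_k|\le\Gamma/8$. The latter event has probability at least $c$, and it implies $J_k^{-2}\le e^{\Gamma/2}$ for $0\le k<N$. We claim that $Ez_{2k}/J_{2k}^2\le1/N$ whenever $2k<N$. Indeed, if this holds for all smaller indices, then \eqref{twostep} gives
\[
z_{2k}\le(1-1/N)^{-k}\sum_{i=0}^kEe^{2(S_{2k}-S_{2i})}\le CNe^{-\Gamma/2},
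\]
so that $Ez_{2k}/J_{2k}^2\le CNe^{-\Gamma}\le1/N$. Hence there is no restart in $[1,N]$. By the strong Markov property, the expected number of restarts in $[0,N)$ is at most $C$, from any starting point.

\textit{Step 2: visits between restarts.} Let $I_0=\{z:Ez\ge1\}$ and $I_j=\{z:e^{-j}\le Ez<e^{1-j}\}$ for $j\ge1$. Each visit to $I_0$ is followed by a restart with probability at least $\PP(J_0<1)>0$.

For $j\ge1$, choose $\epsilon_0>0$ with $\PP(2S_2>\epsilon_0)>0$, and cut $I_j$ into boundedly many intervals of logarithmic length at most $\epsilon_0$. Start in one of them. With probability at least $c/(1+j)$, the walk $(2S_{2k})_{k\ge1}$ stays above $\epsilon_0$ until it exceeds $j$, and the next hopping amplitude is smaller than $1$. By \eqref{twostep}, the chain then restarts before it returns to this interval. Together with Step 1, this gives
\begin{equation}\label{green}
\sup_z\EE_z\sum_{0\le n<N}\one_{I_j}(z_n)\le C(1+j).
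\end{equation}

On $I_j$ we have $\alpha\le e^{\theta(1-j)}$ and $\beta\le e^{-\theta(2\Gamma-j)}$. A visit to $I_j$ with $j>2\Gamma+1$ is a restart. So the two sums in (i) have expectations at most $C$ and $C\Gamma$, uniformly in $z$. By the Markov property, their second moments are at most twice the squares of these bounds.

\medskip\noindent
\textbf{Item (ii).} Since $\EE[J_0^{-2\theta}]<\infty$, we have $\EE_z[\kappa_0]\le C\alpha(z)$, which gives the first bound. By \eqref{q}, $\Delta_1^-=0$ if $z_0<0$. Let $k(r)=(|1-e^r|^{-1/2}-1)^+$. For $z>0$,
\[
\EE_z[e^{\Delta_1^-/2}-1]=\frac12\int k(r)\,g\Big(\frac{\log(Ez)-r}2\Big)\dr r\le C\alpha(z),
\]
because $g(t)\le C\min(1,e^{2\theta t})$ and $k(r)(1+e^{-\theta r})$ is integrable. Put $f_n=e^{\lambda_0\Delta_n^-}-1$. For $\lambda_0\le1/2$, convexity gives $f_n\le2\lambda_0(e^{\Delta_n^-/2}-1)$. So $\sup_z\EE_z\sum_{n=1}^Nf_n\le1/2$ if $\lambda_0$ is small. Expanding the product and using the Markov property, as in Khasminskii's lemma, we get $\EE_z\prod_{n=1}^N(1+f_n)\le\sum_{i\ge0}2^{-i}=2$.

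\medskip\noindent
\textbf{Item (iii).} Stationarity, Step 1 and \eqref{green} give $\PP(Y_0\in[y,y+1],z_0>0)\le C/\Gamma$ for all $y$. If $z_0<0$, then $z_{-1}>0$ and $\frac12\log(|z_0|+E)=\xi_{-1}-Y_{-1}$. The left side is a $1$-Lipschitz function of $Y_0$, and $\xi_{-1}$ is independent of $z_{-1}$. So the same bound holds on $\{z_0<0\}$. The first claim follows from the decay of $g$.

That claim says that $\frac12\log|z_0-E|=\xi_{-1}-Y_{-1}$ has a density bounded by $C/\Gamma$. The second claim follows by a change of variable, whose Jacobian $|z_0/(z_0-E)|$ is at most $2$ when $|z_0|>2E$.
\end{proof}

Given a constant $c_1>0$, let $R_n$ be the smallest integer $R\ge N$ such that $|q_{n-r}|\le e^{-c_1r/\Gamma}|q_n|$ for all $r\ge R$. Since $\psi_k^2\le|q_k|+|q_{k-1}|$, for each $p$ we have
\begin{equation}\label{tail}
\sum_{r\ge R_n}r^p\big(|q_{n-r}|+\psi_{n-r}^2\big)\le C_pe^{-c\Gamma}|q_n| .
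\end{equation}

\begin{lemma}\label{growth}
For a suitable $c_1$, we have $\PP(\max_{0\le n<N}R_n>kN)\le Ce^{-ck}$ for all $k\ge1$. Moreover, the variables $\max_{0\le n<N}M_n/|q_n|$ are tight as $E\downarrow0$.
\end{lemma}

\begin{proof}
By the central limit theorem, \eqref{confine} and Lemma \ref{occupation}-(ii), the event
\[
|S_N-S_2|\ge3\Gamma,\qquad|Z_2|,|Z_N|\le\Gamma,\qquad D_{0,N}\le\Gamma/2
\]
has $\PP_z$-probability at least $c$, uniformly in $z$. On this event \eqref{Z} gives $\sum_{n=1}^N|\Delta_n|\ge2\Gamma$, so $A_N\ge\Gamma$. In all cases $A_N\ge-D_{0,N}$, and $\EE_ze^{D_{0,N}/\Gamma}\le2^{1/(\lambda_0\Gamma)}\to1$. Hence $\sup_z\EE_ze^{-A_N/\Gamma}\le e^{-c_0}$ for some $c_0>0$.

For $n\in[0,N]$ and $m\in[-(i+1)N,-iN]$,
\[
A_n-A_m\ge G_i:=-D_{-(i+1)N,-iN}+(A_0-A_{-iN})-D_{0,N}.
\]
The Markov property gives $\EE e^{-G_i/\Gamma}\le4e^{-c_0i}$. So, outside an event of probability $Ce^{-c_0k/2}$, we have $G_i\ge c_0i\Gamma/2$ for all $i\ge k$. As $n-m\le3iN$, this implies $\max_nR_n\le(k+1)N$ if $c_1$ is small enough.

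On the event $\{\max_nR_n\le kN\}$, \eqref{M} and \eqref{tail} give
\[
\max_{0\le n<N}\frac{M_n}{|q_n|}\le2+2e^{D_{-kN,N}}\sum_{-kN\le i<N}\kappa_i .
\]
For fixed $k$, the right side is tight by Lemma \ref{occupation}-(ii).
\end{proof}

The next lemma transfers these bounds to $\Lambda_E$, which charges a rare event.

\begin{lemma}\label{transfer}
\begin{enumerate}[label=(\roman*)]
\item Let $B_0$ be an event depending on $(z_k)_{k\le0}$. Let $B_n$ be its shifts and $B_0'$ the same event for the primed chain. Then
\[
\Lambda_E(B_0\cup B_0')\le C\Gamma^{-3}\,\PP\Big(\bigcup_{0\le n<N}B_n\Big)^{1/2}.
\]
\item For $p\ge0$, the quantity $\Lambda_E[\sum_n|n|^p\psi_n^2]$ is at most $C_p\Gamma^{2p-3}$ for small $E$. It is bounded on $[E_0,2b]$ for each $E_0>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_0,z_0'>0$ and put $x=Ez_0$, $y=E/z_0'$. Then $g(Y_0+Y_0')\le C\min(1,x/y)^\theta$, and $\min(1,x/y)\min(1,y)\le\min(1,x)$. As $\theta\le1/2$, we get $\Lambda_E\le C\alpha(z_0)\beta(z_0')\cdot\PP$. By stationarity, the Cauchy--Schwarz inequality and Lemma \ref{occupation}-(i),
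\[
\EE[\alpha(z_0)\one_{B_0}]=\frac1N\EE\sum_{0\le n<N}\alpha(z_n)\one_{B_n}\le\frac CN\PP\Big(\bigcup_{0\le n<N}B_n\Big)^{1/2}.
\]
The same holds for $\beta$ with an extra factor $\Gamma$. Independence of the two chains gives (i).

By (i) and Lemma \ref{growth}, $\Lambda_E$ has mass at most $C\Gamma^{-3}$ and $\Lambda_E(R_0\vee R_0'>kN)\le C\Gamma^{-3}e^{-ck}$. With \eqref{tail} and $|q_0|\le1$, this proves (ii) for small $E$. On $[E_0,2b]$, we use $\Lambda_E\le C\PP$ and \eqref{furst}.
\end{proof}

\subsection{Brownian representation and local time}\label{brown}

\begin{proposition}\label{local}
In law, locally uniformly in $t\in\mathbb R$,
\[
\Gamma^{-1}\big(Z_{\lfloor tN\rfloor},\,S_{\lfloor tN\rfloor},\,A_{\lfloor tN\rfloor}\big)\longrightarrow\big(\bar Z_t,\,W_t,\,2(\mathcal L^\uparrow_t+\mathcal L^\downarrow_t)\big).
\]
\end{proposition}

\begin{proof}
\textit{Step 1: the process.} Fix an integer $K$ and put $r=\Gamma/2+\sqrt\Gamma$. By \eqref{confine} and Lemma \ref{occupation}-(ii), with probability tending to $1$, we have $|Z_n|\le r$ for all $|n|\le KN$ and $D_{-KN,KN}\le\sqrt\Gamma$. We work on this event.

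Let $\tilde Z_{-KN}=Z_{-KN}$, and let $\tilde Z_n$ be the projection of $\tilde Z_{n-1}+S_n-S_{n-1}$ onto $[-r,r]$. At each step there are three cases.
\begin{itemize}
\item If $\tilde Z_n=r$, then $Z_n-\tilde Z_n\le0$.
\item If $n$ is even and $Z_n\le-\Gamma/2+\sqrt\Gamma$, then $Z_n-\tilde Z_n\le2\sqrt\Gamma$.
\item Otherwise $\tilde Z$ is not pushed down, and either $n$ is odd or $|z_n|\ge Ee^{2\sqrt\Gamma}$. By \eqref{Z}, $Z-\tilde Z$ then increases by at most $\Delta_n^-/2+e^{-2\sqrt\Gamma}$.
\end{itemize}
Hence $Z-\tilde Z\le3\sqrt\Gamma$ on $[-KN,KN]$. Exchanging the parities gives $Z-\tilde Z\ge-3\sqrt\Gamma$.

The variable $Z_{-KN}$ is independent of the later increments of $S$. By Donsker's theorem and the continuity of the reflection map, the rescaled pair $(Z,S)$ is tight, and every limit point is a reflected Brownian motion together with its driving motion. Since $(Z_{2n})$ is stationary, the initial law of the limit is invariant, hence uniform.

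\textit{Step 2: the additive functional.} By Skorokhod's representation theorem, along any sequence $E\downarrow0$ we may assume that the convergence in Step 1 is almost sure. Consider a compact time interval on which $\bar Z<1/2$. There is a random $\delta>0$ such that, for small $E$, we have $|z_n|\ge Ee^{\delta\Gamma}$ at all the corresponding odd sites. These sites contribute $o(1)$ to $\sum|\Delta_n|$. By \eqref{Z}, the increments of $A$ on this interval are therefore those of $2(Z-S)$, up to $o(1)$. After division by $\Gamma$, they converge uniformly to the increments of $2\mathcal L^\uparrow$, while $\mathcal L^\downarrow$ is constant.

In the same way we obtain the increments of $2\mathcal L^\downarrow$ on intervals where $\bar Z>-1/2$. Finitely many intervals of these two kinds cover $[-K,K]$.
\end{proof}

From now on we work along a sequence $E\downarrow0$, with a coupling in which this convergence is almost sure. Define
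\[
\varepsilon_n=\sgn(z_n),\qquad a_n=N^{-1}\min\{r\ge0:|q_{n-r}|<|q_n|/2\}.
\]
Let $t-\bar a_t$ be the last time before $t$ at which $|\bar Z|=1/2$. Define $\bar\varepsilon_t\in\{-1,1\}$ by $\bar Z_{t-\bar a_t}=-\bar\varepsilon_t/2$. The next lemma says that the mass of the left solution sits at the last point of increase of the local time.

\begin{lemma}\label{peak}
If $n$ is even and $n/N\to t$, then $(\varepsilon_n,a_n)\to(\bar\varepsilon_t,\bar a_t)$ in probability. Moreover $M_0/|q_0|\to1$ in probability and, for each $\eta>0$,
\[
\frac1{|q_0|}\sum_{k\le0}\psi_k^2\,\one_{\{(-1)^k\ne\varepsilon_0\text{ or }|k/N+a_0|>\eta\}}\longrightarrow0\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}
We treat $n=0$ and $\bar\varepsilon_0=1$, the other cases being the same. Write $\bar a=\bar a_0$. If $\eta$ is small and $K$ is large, then outside an event of small probability we have $\eta<\bar a<K-\eta$, $R_0\le KN$, and $\bar Z<1/2$ on $[-\bar a-\eta,0]$. Below, $\delta>0$ is random and does not depend on $E$. Recall from \eqref{q} that $\psi_k^2=E|q_k/z_k|$. We distinguish three ranges of sites.

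For $-\bar a+\eta\le k/N\le0$, we have $|z_k|\ge Ee^{\delta\Gamma}$. So $q_k/q_0\to1$ uniformly, and these sites carry a mass $o(|q_0|)$.

For $|k/N+\bar a|\le\eta$, we have $|q_k/q_0|\le e^{o(\Gamma)}$, because the limit of $A/\Gamma$ is nondecreasing. Also $|z_k|\ge Ee^{\delta\Gamma}$ for odd $k$. So the odd sites in this range carry a mass $o(|q_0|)$.

Finally, $\mathcal L^\uparrow$ is not constant on $[-\bar a-\eta,-\bar a]$. Hence $|q_k/q_0|\le e^{-\delta\Gamma}$ for $-K\le k/N\le-\bar a-\eta$. Together with \eqref{tail}, this shows that the sites with $k/N\le-\bar a-\eta$ carry a mass $o(|q_0|)$.

The total odd mass is thus $o(|q_0|)$. As $q_0$ is the even mass minus the odd mass, we get $q_0>0$, that is $\varepsilon_0=1$, and $M_0\sim q_0$. We have also shown that $|a_0-\bar a|\le\eta+o(1)$. Letting $\eta\to0$ and $K\to\infty$ completes the proof.
\end{proof}

\subsection{Gluing the two sides}\label{glue}

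By Lemma \ref{occupation}-(iii) and independence,
\begin{equation}\label{dom}
\mathsf P_E(B)\le C\,\PP(B)\quad\text{for every event $B$ depending on only one of the two chains.}
\end{equation}

\begin{lemma}\label{length}
For $\lambda\ge0$, we have $\mathsf P_E[e^{-\lambda(a_0+a_0')};\,\varepsilon_0=\varepsilon_0']\to\EE[\tau e^{-\lambda\tau}]$.
\end{lemma}

\begin{proof}
Fix $\varepsilon\in\{-1,1\}$. Put $f_n=\one_{\{\varepsilon_n=\varepsilon\}}e^{-\lambda a_n}$ and
\[
\Phi(y)=\Gamma\,\EE\big[g(y+Y_0')f_0'\one_{\{|z_0'|>2E\}}\big].
\]
By Lemma \ref{occupation}-(iii), $\Phi\le C$ and $|\Phi(y+r)-\Phi(y)|\le C\|g(\cdot+r)-g\|_{L^1}$. So the functions $\Phi$ are uniformly equicontinuous. Proposition \ref{local} gives $\PP(|z_0'|\le2E)\to0$. By \eqref{dom}, we deduce $\mathsf P_E[f_0f_0']=\EE[\Phi(Y_0)f_0]+o(1)$.

Fix $\delta>0$ and an even $n\sim\delta N$. On $\{\bar a_0>\delta\}$, the increments $\Delta_k$ with $-n<k\le0$ are exponentially small in $\Gamma$. By \eqref{Z}, $Y_0-(Y_{-n}+S_0-S_{-n})\to0$ on this event. Using Lemma \ref{peak} at times $0$ and $-n$, we get
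\[
\limsup_{E\downarrow0}\big|\EE[\Phi(Y_0)f_0]-\EE[\Phi(Y_{-n}+S_0-S_{-n})f_{-n}]\big|\le C\big(\lambda\delta+\PP(\bar a_0\le\delta)\big).
\]
The increment $S_0-S_{-n}$ is independent of $(Y_{-n},f_{-n})$, and $\Phi$ is bounded. By the central limit theorem in total variation, we may replace this increment by an independent centered Gaussian of variance $\delta\Gamma^2$.

Let $p_\delta$ be the centered Gaussian density of variance $\delta$. Uniformly in $y$, we have $\int g(t)p_\delta((t-y)/\Gamma)\dr t=p_\delta(y/\Gamma)+o(1)$. Hence the last expectation equals
\[
\EE\Big[p_\delta\Big(\frac{Y_{-n}+Y_0'}\Gamma\Big)f_{-n}f_0'\Big]+o(1)\longrightarrow\iint_{[-1/2,1/2]^2}p_\delta(x+x')F(x)F(x')\,\dr x\,\dr x',
\]
where $F(x)=\EE[\one_{\{\bar\varepsilon_0=\varepsilon\}}e^{-\lambda\bar a_0}\,|\,\bar Z_0=x]$. By reversibility, $F$ is given by the exit problem for a Brownian motion started at $x$. With $k=\sqrt{2\lambda}$, this gives $F(x)=\sinh(k(\frac12-\varepsilon x))/\sinh k$, extended by continuity at $k=0$. We let $\delta\to0$ and sum over $\varepsilon$. The limit is
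\[
2\int_0^1\frac{\sinh(kx)\sinh(k(1-x))}{\sinh^2k}\dr x=\frac{k\cosh k-\sinh k}{k\sinh^2k}=-\frac{\dr}{\dr\lambda}\frac{k}{\sinh k}=\EE[\tau e^{-\lambda\tau}].\qedhere
\]
\end{proof}

The second formula in \eqref{two} does not see states with small $\|q\|_1$. We show that there are few of them.

\begin{lemma}\label{short}
We have $\lim_{\eta\to0}\limsup_{E\downarrow0}\Gamma^3\Lambda_E(\|q\|_1\le\eta N)=0$.
\end{lemma}

\begin{proof}
Consider the conditions
\[
z_0>1,\qquad\frac{M_0}{|q_0|}\le K,\qquad\frac{M_0'}{|q_0'|}\le K,\qquad\max_{0\le k\le\delta N}|Z_{-k}-Z_0|\le\frac\Gamma4 .
\]
Since $\Lambda_E\le C\alpha(z_0)\cdot\PP$, the first fails on a set of measure at most $CE^\theta$. To the others we apply Lemma \ref{transfer}-(i), with Lemma \ref{growth} and Proposition \ref{local}. They fail on a set whose measure is an arbitrarily small multiple of $\Gamma^{-3}$, provided $K$ is large, $\delta$ is small, and then $E$ is small.

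Assume that all four conditions hold. For $\psi^E$ we have $|q_0|=|q_0'|$ and $M_0+M_0'=2$, so $q_0\ge1/K$. Let $-\delta N\le k\le0$. If $k$ is odd, then $q_{k-1}=q_k+\psi_k^2\ge q_k$. If $k$ is even, then $Y_k\ge-\Gamma/4$, and \eqref{q} gives $q_{k-1}/q_k\ge1-e^{-\Gamma/2}$. Therefore $q_k\ge q_0/2$ on this whole range, and $\|q\|_1\ge\delta N/(2K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{singlet}]
By \eqref{dom}, the last two assertions of Lemma \ref{peak} hold under $\mathsf P_E$ for both chains, and $R_0/N$, $R_0'/N$ are tight under $\mathsf P_E$. Work on $\{\varepsilon_0=\varepsilon_0'\}=\{z_0z_0'>0\}$. Each side of $\psi^E$ has mass $(1+o(1))|q_0|$, so $|q_0|\to1$.

The reflection $n\mapsto1-n$ exchanges the sublattices. Hence one of the measures $u^2,v^2$ concentrates within $o(N)$ of $-a_0N$, and the other within $o(N)$ of $a_0'N$. With \eqref{tail} and \eqref{wass}, this gives, in $\mathsf P_E$-measure,
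\[
w_p/N\to0,\qquad\ell/N-(a_0+a_0')\to0,\qquad\|q\|_1/N-(a_0+a_0')\to0 .
\]

Let $G$ be a bounded continuous function of $(\|q\|_1,\ell,w_p)/N$. By Lemma \ref{length} and \eqref{two}, $\Gamma\Lambda_E[\|q\|_1G]\to\EE[\tau G(\tau,\tau,0)]$. If $G$ vanishes when its first argument is near $0$, we may divide $G$ by this argument and obtain
\begin{equation}\label{final}
\Gamma N\,E\rho(E)\,\QQ_E[G]=\Gamma N\Lambda_E[G]\longrightarrow\EE[G(\tau,\tau,0)].
\end{equation}
By Lemma \ref{short}, \eqref{final} holds for all bounded continuous $G$. The choice $G=1$ gives (i), since $\Gamma N\sim\Gamma^3/s^2$. General $G$ then gives $(\ell/N,w_p/N)\to(\tau,0)$ in law under $\QQ_E$. All moments of these variables are bounded, by Lemma \ref{transfer}-(ii) and Jensen's inequality. This proves (ii) and (iii).
\end{proof}

\subsection{Transport and entropy}\label{end}

By \eqref{two} and Lemma \ref{transfer}-(ii), $\rho(E)\QQ_E[1+\ell^p+w_p^p]$ is essentially bounded on $[E_0,2b]$. So energies away from $0$ contribute $O(1)$ to the integrals below.

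\begin{proof}[Proof of Theorem \ref{main}-(i)-(iii)]
Let $\phi,\phi'$ range over an orthonormal eigenbasis of $H$. The identity \eqref{mtp} extends to absolutely summable weights and to negative energies. Applied to $\omega_0=\phi_0\,(V\one_{I'}(H)V\phi)_0$, it gives
\[
\mathfrak m=\EE\sum_{\phi,\phi'}\phi_0^2\,|\langle\phi',V\phi\rangle|^2\,\delta_{(E_\phi,E_{\phi'})}.
\]
By Lemma \ref{transfer}-(ii), $X\phi\in\ell^2$, and so $|\langle\phi',V\phi\rangle|=|E_\phi-E_{\phi'}|\,|\langle\phi',X\phi\rangle|$. In particular $\mathfrak m$ does not charge the diagonal. For $\phi=(u+v)/\sqrt2$ and $\bar\phi=(u-v)/\sqrt2$,
\[
X\phi=\frac{x(u)+x(v)}2\phi+\frac{x(u)-x(v)}2\bar\phi+\frac{(X-x(u))u+(X-x(v))v}{\sqrt2}.
\]
The last term is orthogonal to $\phi$ and $\bar\phi$, and its squared norm is $w_2^2/2$.

Write $(E-E')^{-2}\mathfrak m=\mathfrak d_1+\mathfrak d_2$, where $\mathfrak d_1$ is the part carried by $\{E'=-E\}$. Both measures are symmetric. Their marginals have even densities $k_1,k_2$, and Theorem \ref{singlet} gives, as $E\downarrow0$,
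\[
k_1(E)=\tfrac14\rho(E)\QQ_E[\ell^2]\sim\frac7{180s^2}\frac\Gamma E,\qquad k_2(E)=\tfrac12\rho(E)\QQ_E[w_2^2]=o\Big(\frac\Gamma E\Big).
\]

\noindent\textbf{Item (i).} The contribution of $\mathfrak d_1$ to $\bar\sigma(\nu)$ is
\[
\frac\pi\nu\int_0^{\nu/2}2Ek_1(E)\,\dr E\sim\frac{7\pi}{180s^2}\log\frac1\nu .
\]
On the domain of integration, $E'-E=|E|+|E'|\le\nu$. So $\mathfrak d_2$ contributes at most $\frac{4\pi}\nu\int_0^\nu Ek_2(E)\dr E=o(\log\frac1\nu)$.

\medskip\noindent\textbf{Item (iii).} We have $e^{itH}Xe^{-itH}\delta_0=\int_0^te^{irH}Ve^{-irH}\delta_0\,\dr r$. By cyclicity of the trace per unit volume,
\[
\EE\|Xe^{-itH}\delta_0\|^2=\int|e^{itE}-e^{itE'}|^2\,(\mathfrak d_1+\mathfrak d_2)(\dr E,\dr E').
\]
Since $\int_0^1\sin^2(tE)\log(1/E)E^{-1}\dr E\sim\frac14\log^2t$, the measure $\mathfrak d_1$ contributes
\[
8\int_0^{2b}\sin^2(tE)k_1(E)\,\dr E\sim\frac7{90s^2}\log^2t .
\]
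The integrand is at most $2|e^{itE}-1|^2+2|e^{itE'}-1|^2$. So $\mathfrak d_2$ contributes at most $C\int_0^{2b}\min(1,tE)^2k_2(E)\dr E=o(\log^2t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}-(ii)]
\textit{Step 1: comparison with a number of singlets.} The vectors $u^j,v^j$ form an orthonormal basis $\mathcal B$ of $\ell^2(\mathbb Z)$, and $U=\sgn(H)$ exchanges $u^j$ and $v^j$. Put $K=(1-\chi)U\chi$. Then $K^*K=\chi-(\chi U\chi)^2$ and $\chi\one_{(-\infty,0)}(H)\chi=(\chi-\chi U\chi)/2$. As $h(x)=h(1-x)$, we get
\[
\mathcal S_L=\sum_if(\mathsf s_i(K)),\qquad f(y)=h\Big(\frac{1+\sqrt{1-y^2}}2\Big).
\]
Here $f(0)=0$ and $f(1)=\log2$. With $r=\sqrt{1-y^2}$, the derivative $f'(y)=(y/r)\,\mathrm{artanh}(r)$ is bounded.

Let $I=(\frac12,L+\frac12]$, and let $\Pi$ be the projection onto the span of those $e\in\mathcal B$ with $x(e)\in I$. Then $K'=(1-\Pi)U\Pi$ is a partial isometry. Its rank $\mathcal N$ is the number of $j$ such that exactly one of $x(u^j),x(v^j)$ lies in $I$. It is finite by Step 2. Since $K-K'=(\Pi-\chi)U\chi+(1-\Pi)U(\chi-\Pi)$, Mirsky's inequality gives
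\begin{equation}\label{compare}
|\mathcal S_L-f(1)\mathcal N|\le C\|\chi-\Pi\|_{\mathrm{tr}}\le C\sum_{e\in\mathcal B}\big\|\chi e-\one_I(x(e))\,e\big\| .
\end{equation}

\textit{Step 2: the main term.} The number of integer translates of $I$ containing exactly one of $x(u),x(v)$ is $2\min(L,\ell)+O(1)$. By \eqref{mtp} and \eqref{palm},
\[
\EE[\mathcal N]=2\int\rho(E)\QQ_E[\min(L,\ell)]\,\dr E+O(1).
\]
The range $\Gamma>\sqrt L$ contributes at most $CL\int_{\sqrt L}^\infty\Gamma^{-3}\dr\Gamma=O(1)$. In the range $\Gamma\le\sqrt L$, we use $0\le\ell-\min(L,\ell)\le\ell^2/L$. Replacing $\min(L,\ell)$ by $\ell$ thus costs $O(1)+CL^{-1}\int_1^{\sqrt L}\Gamma\,\dr\Gamma=O(1)$. By Theorem \ref{singlet},
\[
\EE[\mathcal N]\sim2\int_1^{\sqrt L}\frac{s^2}{\Gamma^3}\,\frac{\Gamma^2}{3s^2}\,\dr\Gamma=\frac13\log L .
\]

\textit{Step 3: the error.} For $e\in\{u,v\}$, let $\Omega(e)$ be the sum of $\|\chi e-\one_I(x(e))e\|$ over all integer translates of the block. By \eqref{mtp}, the sum in \eqref{compare} has expectation $\int\rho(E)\QQ_E[\Omega(u)+\Omega(v)]\dr E$. We give two bounds on $\Omega(e)$.

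A site $n$ contributes to $\|\chi e-\one_I(x(e))e\|^2$ only if an endpoint $y$ of $I$ lies between $n$ and $x(e)$. By Markov's inequality,
\[
\Omega(e)\le2\sum_{y\in\mathbb Z+1/2}\min\Big(1,\frac{w_4^2}{|y-x(e)|^2}\Big)\le C(1+w_4).
\]
Since $\QQ_E[w_4]=o(\Gamma^2)$, the range $\Gamma\le\sqrt L$ contributes $o(\log L)$.

For the second bound, let $\chi_y$ be the projection onto $\{y+1,\dots,y+L\}$, so that $\Omega(e)\le L+\sum_y\|\chi_ye\|$. Put $k_y=1+(y-x(e))^2/(L+w_2)^2$. Then $\sum_yk_y^{-1}\le C(L+w_2)$ and $\sum_yk_y\|\chi_ye\|^2\le CL$. The Cauchy--Schwarz inequality gives $\Omega(e)\le C(L+\sqrt{Lw_2})$. So the range $\Gamma>\sqrt L$ contributes at most
\[
C\int_{\sqrt L}^\infty\Gamma^{-3}\big(L+\sqrt L\,\Gamma\big)\,\dr\Gamma=O(1).
\]
Thus $\EE|\mathcal S_L-\mathcal N\log2|=o(\log L)$, and Step 2 concludes the proof.
\end{proof}

\section{Applications}\label{appli}

\noindent\textbf{The random XX chain.} The Jordan--Wigner transformation maps $\frac12\sum_nJ_n(\sigma^x_n\sigma^x_{n+1}+\sigma^y_n\sigma^y_{n+1})$ to free fermions with one-particle operator $H$. In the quasi-free ground state, $\bar\sigma$ is the averaged spin conductivity, and $\mathcal S_L$ is the entropy of $L$ consecutive spins \cite{VLRK}. For couplings with density $\gamma x^{\gamma-1}$ on $(0,1)$ we have $s=1/\gamma$, so $\bar\sigma(\nu)\sim\frac{7\pi}{180}\gamma^2\log\frac1\nu$. The leading term of the entropy does not depend on $\gamma$.

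\medskip\noindent\textbf{R\'enyi entropies and magnetization.} The proof of Theorem \ref{main}-(ii) only uses that $f$ is Lipschitz and $f(0)=0$. For any such $f$, it gives
\[
\EE\sum_if(\mathsf s_i(K))=\tfrac13f(1)\log L+o(\log L).
\]
This covers the R\'enyi entropies of finite index at least $1/2$, whose means are therefore all equivalent to $\frac{\log2}3\log L$. The choice $f(y)=y^2/4$ gives the quantum variance of the magnetization $\frac12\sum_{n=1}^L\sigma^z_n$. Its mean is equivalent to $\frac1{12}\log L$.

\medskip\noindent\textbf{The critical random Ising chain.} Consider $-\sum_n(J_{2n}\sigma^x_n\sigma^x_{n+1}+J_{2n-1}\sigma^z_n)$, where the couplings and the transverse fields have the same law. In Majorana variables, its one-particle operator is conjugate to a multiple of $H$ by a diagonal unitary. The entropy of $L$ spins in the quasi-free ground state is then $\frac12\mathcal S_{2L}$, see Igl\'oi and Juh\'asz \cite{IJ}. Its mean is equivalent to $\frac{\log2}6\log L$, as also predicted in \cite{RM}.

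\begin{thebibliography}{99}\small
\bibitem{Bet} L. B\'ethencourt. Stable limit theorems for additive functionals of one-dimensional diffusion processes. arXiv preprint, April 2021.
\bibitem{BL} P. Bougerol and J. Lacroix. \emph{Products of Random Matrices with Applications to Schr\"odinger Operators}. Birkh\"auser, 1985.
\bibitem{BF} A. Bovier and A. Faggionato. Spectral analysis of Sinai's walk for small eigenvalues. \emph{Ann. Probab.} 36, 2008.
\bibitem{CGH} O. Collin, G. Giacomin and Y. Hu. Infinite disorder renormalization fixed point for the continuum random field Ising chain. \emph{Probab. Theory Related Fields}, 2024.
\bibitem{DMH} K. Damle, O. Motrunich and D. A. Huse. Dynamics and transport in random antiferromagnetic spin chains. \emph{Phys. Rev. Lett.} 84, 2000.
\bibitem{DeSS} F. Delyon, B. Simon and B. Souillard. Localization for off-diagonal disorder and for continuous Schr\"odinger operators. \emph{Comm. Math. Phys.} 109, 1987.
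\bibitem{DSS} J. De Moor, C. Sadel and H. Schulz-Baldes. Footprint of a topological phase transition on the density of states. \emph{Lett. Math. Phys.} 113, 2023.
\bibitem{DL} L. Dumaz and C. Labb\'e. Anderson localization for the 1-d Schr\"odinger operator with white noise potential. arXiv:2212.04862.
\bibitem{Dys} F. J. Dyson. The dynamics of a disordered linear chain. \emph{Phys. Rev.} 92, 1953.
\bibitem{ER} T. P. Eggarter and R. Riedinger. Singular behavior of tight-binding chains with off-diagonal disorder. \emph{Phys. Rev. B} 18, 1978.
\bibitem{Fis} D. S. Fisher. Random antiferromagnetic quantum spin chains. \emph{Phys. Rev. B} 50, 1994.
\bibitem{FT} N. Fournier and C. Tardif. One dimensional critical kinetic Fokker--Planck equations, Bessel and stable processes. \emph{Comm. Math. Phys.} 381, 2021.
\bibitem{IJ} F. Igl\'oi and R. Juh\'asz. Exact relationship between the entanglement entropies of XY and quantum Ising chains. \emph{Europhys. Lett.} 81, 2008.
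\bibitem{KLM} A. Klein, O. Lenoble and P. M\"uller. On Mott's formula for the ac-conductivity in the Anderson model. \emph{Ann. of Math.} 166, 2007.
\bibitem{KV} M. Kotowski and B. Vir\'ag. Dyson's spike for random Schr\"odinger operators and Novikov--Shubin invariants of groups. \emph{Comm. Math. Phys.} 352, 2017.
\bibitem{KLRS} \L. Kruk, J. Lehoczky, K. Ramanan and S. Shreve. An explicit formula for the Skorokhod map on $[0,a]$. \emph{Ann. Probab.} 35, 2007.
\bibitem{Laf} N. Laflorencie. Scaling of entanglement entropy in the random singlet phase. \emph{Phys. Rev. B} 72, 2005.
\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{Mir} L. Mirsky. Symmetric gauge functions and unitarily invariant norms. \emph{Quart. J. Math.} 11, 1960.
\bibitem{MDH} O. Motrunich, K. Damle and D. A. Huse. Dynamics and transport in random quantum systems governed by strong-randomness fixed points. \emph{Phys. Rev. B} 63, 2001.
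\bibitem{MPS} P. M\"uller, L. Pastur and R. Schulte. How much delocalisation is needed for an enhanced area law of the entanglement entropy? \emph{Comm. Math. Phys.} 376, 2020.
\bibitem{PS} L. Pastur and V. Slavin. Area law scaling for the entropy of disordered quasifree fermions. \emph{Phys. Rev. Lett.} 113, 2014.
\bibitem{Pro} Yu. V. Prokhorov. A local theorem for densities. \emph{Dokl. Akad. Nauk SSSR} 83, 1952.
\bibitem{RM} G. Refael and J. E. Moore. Entanglement entropy of random quantum critical points in one dimension. \emph{Phys. Rev. Lett.} 93, 2004.
\bibitem{RV} B. Rifkind and B. Vir\'ag. Eigenvectors of the 1-dimensional critical random Schr\"odinger operator. \emph{Geom. Funct. Anal.} 28, 2018.
\bibitem{SW} B. Simon and T. Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. \emph{Comm. Pure Appl. Math.} 39, 1986.
\bibitem{VLRK} G. Vidal, J. I. Latorre, E. Rico and A. Kitaev. Entanglement in quantum critical phenomena. \emph{Phys. Rev. Lett.} 90, 2003.
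\end{thebibliography}

\end{document}
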